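\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{\textup{(\theenumi)}}

\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Aa}{\mathbb{A}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\UU}{\mathbb{U}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ii}{\mathrm{i}}
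\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\sm}{\setminus}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}

\title[Random block operators in two dimensions]{Vanishing density of states for random block operators in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the random block operators of symmetry class $C$I which describe quasi-particles in dirty superconductors, with on-site disorder in both the diagonal and the off-diagonal blocks. In two dimensions we prove that the density of states vanishes at the Fermi energy: the integrated density of states obeys $|\cN(E)-\cN(0)|\le C|E|^{1+\alpha}$ for some $\alpha>0$. No spectral gap is assumed, the disorder may be arbitrarily weak, and a $d$-wave pair potential may be present. For such disorder this confirms a prediction of Senthil and Fisher, up to the value of the exponent. We also show that the Green function at the Fermi energy decays like a power of the distance. The proof is a Mermin--Wagner argument for a Gaussian zero mode. Its law contains a non-local determinant, which is controlled by plurisubharmonicity.
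\end{abstract}

\maketitle

\section{Introduction}

In the mean-field theory of superconductivity \cite{dG}, the excitations of a sample are the eigenstates of a Bogoliubov--de Gennes Hamiltonian. If the sample is invariant under time reversal and spin rotations, this Hamiltonian belongs to class $C$I of Altland and Zirnbauer \cite{AZ}. On the lattice it takes the form
\begin{equation}\label{HH}
 \HH:=\mat{H}{B}{B}{-H}\qquad\text{on}\quad \ell^2(\ZZ^d)\oplus\ell^2(\ZZ^d)
\end{equation}
with real symmetric $H$ and $B$. Its spectrum is symmetric about the Fermi energy $E=0$. Impurities are modelled by
\begin{equation}\label{model}
 H=H_0+V,\qquad B=B_0+b,
\end{equation}
where $V$ and $b$ are random multiplication operators. The kinetic term $H_0$ is, for instance, the discrete Laplacian shifted by a chemical potential. The choice $B_0=0$ describes $s$-wave pairing. Planar $d$-wave pairing corresponds to $B_0=\beta(\Delta_1-\Delta_2)$, where $\Delta_j$ is the discrete Laplacian in direction $j$.

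Kirsch, Metzger and M\"uller \cite{KMM} began the mathematical study of \eqref{HH} for $B_0=0$. They bounded the density of states when $H$ or $b$ is strictly positive, and they obtained Lifshits tails at the edges of the resulting gap around zero. Localization near these edges is due to Gebert and M\"uller \cite{GM}. Related block models were treated at strong disorder in \cite{ESS,IM}, and Wegner and Minami estimates with both $V$ and $b$ random appear in \cite{ES}.

The question that has occupied the physics literature concerns the case without a gap: does a two-dimensional dirty superconductor have a non-zero density of states at the Fermi energy? This number determines the specific heat and the spin susceptibility at low temperature. Self-consistent approximations give a positive value for arbitrarily weak disorder, see e.g.\ \cite{Lee}. Nersesyan, Tsvelik and Wenger \cite{NTW} argued that it is zero, because a positive value would break a continuous symmetry of the replicated field theory. Ziegler, Hettler and Hirschfeld \cite{ZHH} found a positive value in a solvable model, which was later seen to have an extra conservation law and to belong to another symmetry class \cite{ASZ}. From a non-linear sigma model, Senthil and Fisher \cite{SF} predicted that the density of states at $E=0$ is an order parameter in class $C$I. It should be positive in the metallic phase in $d=3$. In $d=2$ the density of states should vanish like $|E|$ at every disorder strength, although for weak disorder this happens only below an exponentially small energy. See \cite{ASZ,HA} for reviews. To our knowledge the vanishing has not been proved for any gapless, weakly disordered lattice model in this class.

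We prove it for \eqref{HH} and \eqref{model} in $d=2$, whenever the pair $(V(x),b(x))$ has a bounded and almost everywhere continuous density with some finite moment. The integrated density of states then satisfies
\begin{equation}\label{intro-main}
 |\cN(E)-\cN(0)|\le C|E|^{1+\alpha}
\end{equation}
for some $\alpha>0$. In particular $\cN'(0)=0$. This is in contrast to the scalar Anderson model, whose density of states is positive inside the spectrum \cite{We,HM}. We do not obtain the predicted exponent $\alpha=1$, and we do need randomness in both $V$ and $b$, however weak.

The idea of the proof is the following. The operator $\HH$ is equivalent to the Hermitization of $a=H+\ii B$, a Schr\"odinger operator with the \emph{complex} random potential $W=V+\ii b$. Up to a small error, the local density of states is the variance of a Gaussian solution $\psi$ of $a\psi=0$ in a large box. Since $\psi$ determines $W$, we can use it as the variable of integration. Its law is a product of local factors and one non-local determinant, and inside the box it is invariant under $\psi\mapsto\e^z\psi$ for $z\in\CC$. We break this symmetry slowly, replacing $\psi$ by $\e^{z\theta}\psi$ with a logarithmic profile $\theta$. We have no bound on the change of the determinant. However, its logarithm is subharmonic in $z$, so on average over a circle it changes in the favourable direction.

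Such deformations go back to Mermin and Wagner \cite{MW}, McBryan and Spencer \cite{McS} and Pfister \cite{Pf}. The device of keeping $\theta$ constant near sites with non-smooth weights is taken from Ioffe, Shlosman and Velenik \cite{ISV}. The closest earlier results are the power-law bounds of Kozma and Peled \cite{KP} and Sabot \cite{Sa} for the vertex-reinforced jump process and the supersymmetric hyperbolic sigma model; see also \cite{MR,BHS}. There a log-convex determinant plays the role of our log-subharmonic one. Those models are simplified versions of the field theories of disordered systems, whereas here the argument is carried out for the random operator itself. A recent preprint \cite{OA} on pure point spectrum for the scalar planar Anderson model also uses absorbing sites, a logarithmic profile and a submean inequality. We use none of its results.

The paper is organised as follows. Section~\ref{sec:basic} collects deterministic facts about block operators with site-dependent absorption. Section~\ref{sec:apriori} specifies the randomness and derives a priori bounds. The main results are Theorem~\ref{thm:dos} on the density of states and Theorem~\ref{thm:green} on the Green function in Section~\ref{sec:main}. There we reduce both to a Mermin--Wagner estimate, and we show that \eqref{intro-main} cannot hold in general with $\alpha>1$. Section~\ref{sec:modes} introduces the Gaussian zero mode and shows that it rarely varies by large factors between neighbouring sites. Section~\ref{sec:MW} proves the Mermin--Wagner estimate.

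\section{Basic properties of block operators with absorption}\label{sec:basic}

In this section $\Lambda$ is a finite set, $H$ and $B$ are real symmetric matrices on $\CC^\Lambda$, and $\HH$ is given by \eqref{HH}. The matrix $a:=H+\ii B$ is complex symmetric, $a^\top=a$. We write $a=T+W$ with $W$ diagonal, keep $T$ fixed and regard the entries $W_x\in\CC$ as variables. Functions on $\Lambda$ are identified with multiplication operators, which act on both components of $\CC^\Lambda\oplus\CC^\Lambda$. We write $\one_A$ for the indicator function of $A$ and $\one_x:=\one_{\{x\}}$.

For a function $\eta:\Lambda\to[0,\infty[$, called the \emph{absorption}, we set
\begin{equation}
 \Aa(\eta):=\mat{\eta}{-a^*}{a}{\eta}.
\end{equation}
If $\Aa(\eta)$ is invertible, we denote its inverse by $\GG=\GG(\eta)$ and the $2\times2$ block of $\GG$ at a pair of sites by $\GG(x,y)$. The upper left $\Lambda\times\Lambda$ block of $\GG$ is called $K=K(\eta)$.

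\begin{lemma}\label{lem:chiral}
The unitary $\UU:=\frac1{\sqrt2}\left(\begin{smallmatrix}1&-\ii\\-\ii&1\end{smallmatrix}\right)$ satisfies $\UU(\eta+\ii\HH)\UU^*=\Aa(\eta)$. Whenever $\GG$ exists, we have for every vector $\Phi$
\begin{equation}\label{ward}
 \|\eta^{1/2}\GG\Phi\|^2=\|\eta^{1/2}\GG^*\Phi\|^2=\Re\langle\Phi,\GG\Phi\rangle .
\end{equation}
If $\eta>0$, then $\GG$ exists and $K=(\eta+a^*\eta^{-1}a)^{-1}$.
\end{lemma}

\begin{proof}
The first claim is a direct computation. The others follow from $\Aa+\Aa^*=2\eta$ and the Schur complement formula.
\end{proof}

For $P,Q\subseteq\Lambda$ let $a_{PQ}$ be the submatrix with rows $P$ and columns $Q$. Let $\eta_P$ be the restriction of $\eta$ to $P$, and put $\eta^P:=\prod_{x\in P}\eta_x$. We define
\begin{equation}
 Z(P,Q)=Z(P,Q;\eta):=\det\mat{\eta_Q}{-(a_{PQ})^*}{a_{PQ}}{\eta_P},
\end{equation}
as well as $Z(P):=Z(P,P)$ and $Z:=Z(\Lambda)=\det\Aa(\eta)$. For $\eta>0$ we have
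\begin{equation}\label{Zschur}
 Z(P,Q)=\eta^P\det\big(\eta_Q+(a_{PQ})^*\eta_P^{-1}a_{PQ}\big).
\end{equation}

\begin{lemma}\label{lem:Z}
For every $\eta\ge0$,
\begin{equation}\label{minors}
 Z(P,Q)=\sum_{\substack{I\subseteq P,\ J\subseteq Q\\ |I|=|J|}}\eta^{P\sm I}\,\eta^{Q\sm J}\,|\det a_{IJ}|^2 .
\end{equation}
In particular $Z(P,Q)$ is non-decreasing in $\eta$, and the following hold.
\begin{enumerate}
\item If $z\mapsto W(z)$ is entire, then $z\mapsto\ln Z$ is subharmonic or identically $-\infty$.
\item Let $\eta>0$ and $x\in P\cap Q$. There is $w\in\CC$, depending only on $\eta$ and the entries of $a_{PQ}$ other than $W_x$, such that
\[ Z(P,Q)\ge|W_x-w|^2\,Z(P\sm\{x\},Q\sm\{x\}). \]
\end{enumerate}
\end{lemma}

\begin{proof}
For $\eta>0$, insert the Cauchy--Binet formula $\det(1+M^*M)=\sum_{I,J}|\det M_{IJ}|^2$ with $M=\eta_P^{-1/2}a_{PQ}\eta_Q^{-1/2}$ into \eqref{Zschur}. The general case follows by continuity.

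Thus $Z(P,Q)=\|F\|^2$ for a vector $F$ whose entries are polynomials in $W$, which gives (i). Moreover $F=F_0+W_xF_1$, where $F_0$ and $F_1$ do not involve $W_x$, and $\|F_1\|^2=Z(P\sm\{x\},Q\sm\{x\})$. Projecting $F$ on the direction of $F_1$ gives (ii).
\end{proof}

The symmetry $a^\top=a$ enters our proofs through the next lemma.

\begin{lemma}\label{lem:site}
Let $\eta>0$ and $x\in\Lambda$. The Schur complement of $\Aa(\eta)$ onto the site $x$ has the form
\begin{equation}\label{site}
 \GG(x,x)^{-1}=\mat{\sigma}{-\overline{(W_x-w)}}{W_x-w}{\sigma},\qquad \sigma\ge\eta_x ,
\end{equation}
where $w$ and $\sigma-\eta_x$ depend on neither $W_x$ nor $\eta_x$. Consequently, the Hermitian part of $\GG(x,x)$ is $K_{xx}$ times the identity,
\begin{equation}\label{Kxx}
 K_{xx}=\frac{\sigma}{\sigma^2+|W_x-w|^2}\le\|\GG(x,x)\|\le\frac1{|W_x-w|},
\end{equation}
and
\begin{equation}\label{raise}
 Z(\Lambda;\eta+\one_x)\le 2Z(\Lambda;\eta)+2Z(\Lambda\sm\{x\};\eta).
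\end{equation}
\end{lemma}

\begin{proof}
With the Pauli matrices $\tau_1$ and $\tau_3$ we have $\Aa^*=\tau_3\Aa\tau_3$ and, since $a^\top=a$, also $\Aa^\top=\tau_1\Aa\tau_1$. Both relations pass to the Schur complement. They force the form \eqref{site} with real $\sigma$. The term subtracted in the Schur complement involves neither $W_x$ nor $\eta_x$.

If $\Phi\ne0$ and $\Aa\Phi$ is supported at $x$, then $\one_x\Phi\neq0$ and $\sigma\|\one_x\Phi\|^2=\Re\langle\Phi,\Aa\Phi\rangle\ge\eta_x\|\one_x\Phi\|^2$. Hence $\sigma\ge\eta_x$. Inverting \eqref{site} gives \eqref{Kxx}. Finally, $Z(\Lambda)=Z(\Lambda\sm\{x\})(\sigma^2+|W_x-w|^2)$ and $(\sigma+1)^2\le2\sigma^2+2$ give \eqref{raise}.
\end{proof}

\section{Random block operators: a priori bounds}\label{sec:apriori}

We now specialise to $\ZZ^2$, equipped with the maximum norm $|\cdot|$. Let $\HH$ be given by \eqref{HH} and \eqref{model}, with real symmetric $H_0$ and $B_0$. We set $T:=H_0+\ii B_0$ and $W_x:=V(x)+\ii b(x)$. The following two conditions are in force for the rest of the paper.

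\smallskip\noindent
\textup{(T)} There are an integer $R\ge1$ and $\tau>0$ such that $T_{xy}=0$ for $|x-y|>R$, all entries obey $|T_{xy}|\le1/\tau$, and every non-zero off-diagonal entry obeys $|T_{xy}|\ge\tau$.

\smallskip\noindent
\textup{(W)} The $W_x$ are independent and identically distributed, with a bounded density $\phi$ on $\CC\cong\RR^2$ that is continuous Lebesgue-almost everywhere. Moreover $\EE|W_x|^\varrho<\infty$ for some $\varrho>0$.

\smallskip
Condition (T) holds for all periodic $H_0$ and $B_0$ of finite range. Condition (W) holds if $V(x)$ and $b(x)$ are independent with uniform, Gaussian or Cauchy laws of any positive width. It also holds if they are independent and both have densities of the type considered in \cite[Thm.~5.1]{KMM}.

Constants $C,c>0$ depend only on $R$, $\tau$ and $\phi$, and may change from line to line. For $\Lambda\subseteq\ZZ^2$ let $\HH_\Lambda$ be the restriction of $\HH$ to $\ell^2(\Lambda)\oplus\ell^2(\Lambda)$. It is a bounded perturbation of a multiplication operator, hence essentially self-adjoint on the finitely supported vectors. If $T$ is periodic with elementary cell $\Lambda_0$, the integrated density of states is
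\begin{equation}
 \cN(E):=\frac1{2|\Lambda_0|}\,\EE\tr\big[\one_{\Lambda_0}\one_{]-\infty,E]}(\HH)\big].
\end{equation}

We make $\Lambda$ a graph by writing $x\sim y$ if $x\neq y$ and $T_{xy}\ne0$. The set consisting of $x$ and its neighbours is denoted by $[x]$. It has at most $\kappa:=(2R+1)^2$ elements.

For the rest of this section $\Lambda$ is finite, and we use the notation of Section~\ref{sec:basic}. Since $\phi$ is bounded on a two-dimensional space,
\begin{equation}\label{invmom}
 \sup_{w\in\CC}\EE|W_x-w|^{-q}<\infty\qquad\text{for } 0<q<2 .
\end{equation}
As in the fractional moment method \cite{AM}, this is the source of all a priori bounds. If $\Gamma$ is the zero set of $\eta$, then $Z\ge(\eta^{\Lambda\sm\Gamma})^2|\det a_{\Gamma\Gamma}|^2$ by \eqref{minors}. As $\det a_{\Gamma\Gamma}$ is a non-zero polynomial in $W$, the inverse $\GG(\eta)$ exists almost surely for every $\eta\ge0$.

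\begin{lemma}\label{lem:apriori}
For all $\eta\ge0$ and $x,y\in\Lambda$ we have $\EE\|\GG(x,x)\|^{7/4}\le C$ and
\begin{equation}\label{offdiag}
 \EE\|\GG(x,y)\|\le C\,\big(\EE\, K_{xx}(\eta+\one_y)^{3/2}\big)^{1/3}\le C .
\end{equation}
\end{lemma}

\begin{proof}
The first bound follows from \eqref{Kxx} and \eqref{invmom} if $\eta>0$, and from Fatou's lemma in general. Put $\GG^+:=\GG(\eta+\one_y)$. The resolvent identity gives $\GG(x,y)=\GG^+(x,y)\big(1+\GG(y,y)\big)$. By \eqref{ward}, applied to vectors supported at $x$, we have $\|\GG^+(x,y)\|^2\le K_{xx}(\eta+\one_y)$. Now use H\"older's inequality with exponents $3$ and $3/2$.
\end{proof}

The next lemma controls the effect of deleting rows and columns at different sites. We call pairs $(x_1,y_1),\dots,(x_k,y_k)$ \emph{separated} if $x_i\sim y_i$ for all $i$ and the sets $[x_i]$ are pairwise disjoint. We then write $X:=\{x_1,\dots,x_k\}$ and $Y:=\{y_1,\dots,y_k\}$. We also fix $s:=\min\{1,\varrho\}/6$.

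\begin{lemma}\label{lem:delete}
For $0<\eta\le2$ and $k$ separated pairs,
\[ \EE\Big(\frac{Z(\Lambda)}{Z(\Lambda\sm Y,\Lambda\sm X)}\Big)^{s}\le C^k . \]
\end{lemma}

\begin{proof}
Step 1: For $A\subseteq P\cap Q$ we claim
\begin{equation}\label{del1}
 \EE\Big(\frac{Z(P\sm A,Q\sm A)}{Z(P,Q)}\Big)^{1/2}\le C^{|A|}.
\end{equation}
Delete the sites $z_1,z_2,\dots$ of $A$ one at a time. By Lemma~\ref{lem:Z}(ii), the quotient is at most $\prod_j|W_{z_j}-w_j|^{-2}$, where $w_j$ does not depend on $W_{z_1},\dots,W_{z_j}$. Integrating over $W_{z_1},W_{z_2},\dots$ in this order and using \eqref{invmom} proves \eqref{del1}.

Iterating \eqref{raise} gives $Z(P;\eta+\one_A)\le2^{|A|}\sum_{A'\subseteq A}Z(P\sm A';\eta)$ for $A\subseteq P$. Together with \eqref{del1} this yields
\begin{equation}\label{del2}
 \EE\Big(\frac{Z(P;\eta+\one_A)}{Z(P;\eta)}\Big)^{1/2}\le C^{|A|}.
\end{equation}

Step 2: Let $U:=\bigcup_i[x_i]$, and let $\partial U$ be the set of sites in $\Lambda\sm U$ with a neighbour in $U$. Both sets have at most $Ck$ elements. Put $\hat\eta:=\eta+\one_{\partial U}$. By \eqref{ward}, the inverse of the restriction of $\Aa(\hat\eta)$ to $\Lambda\sm U$ has norm at most $1$ when compressed to $\partial U$. So the Schur complement of $\Aa(\hat\eta)$ onto $U$ is the sum of the terms containing $W_z$, $z\in U$, and a matrix of norm at most $C$. Monotonicity in $\eta$ and Hadamard's inequality give
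\begin{equation}\label{del3}
 Z(\Lambda;\eta)\le Z(\Lambda;\hat\eta)\le Z(\Lambda\sm U;\hat\eta)\prod_{z\in U}(C+|W_z|)^2 .
\end{equation}

Step 3: Let $P:=\Lambda\sm Y$, $Q:=\Lambda\sm X$ and $A:=U\sm(X\cup Y)$. Then $P\sm A=(\Lambda\sm U)\cup X$ and $Q\sm A=(\Lambda\sm U)\cup Y$. In the matrix with these rows and columns, the only non-zero entry in row $x_i$ is $T_{x_iy_i}$. Keeping only the terms with $I\supseteq X$ and $J\supseteq Y$ in \eqref{minors}, we get
\[ Z(P\sm A,Q\sm A;\eta)\ge\tau^{2k}Z(\Lambda\sm U;\eta). \]
With \eqref{del3} this shows
\[
 \frac{Z(\Lambda;\eta)}{Z(P,Q;\eta)}\le\tau^{-2k}\prod_{z\in U}(C+|W_z|)^2\cdot
 \frac{Z(\Lambda\sm U;\hat\eta)}{Z(\Lambda\sm U;\eta)}\cdot\frac{Z(P\sm A,Q\sm A;\eta)}{Z(P,Q;\eta)} .
\]
Apply H\"older's inequality to the three factors. Since $6s\le\varrho$ and $3s\le1/2$, the claim follows from (W), \eqref{del2} and \eqref{del1}.
\end{proof}

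\section{Two dimensions: vanishing of the density of states}\label{sec:main}

We can now state the main results. Neither requires a gap, a sign condition or a lower bound on the strength of the disorder.

\begin{theorem}\label{thm:dos}
Assume \textup{(T)} and \textup{(W)}. There are $\alpha>0$ and $C<\infty$, depending only on $R$, $\tau$ and $\phi$, such that for every finite or infinite $\Lambda\subseteq\ZZ^2$, every $x\in\Lambda$ and every $\varepsilon\in\,]0,1]$,
\begin{align}
 \EE\tr\big[\one_x\,\varepsilon(\HH_\Lambda^2+\varepsilon^2)^{-1}\big]&\le C\varepsilon^{\alpha},\label{dos1}\\
 \EE\tr\big[\one_x\,\one_{[-\varepsilon,\varepsilon]}(\HH_\Lambda)\big]&\le C\varepsilon^{1+\alpha}.\label{dos2}
\end{align}
In particular, if $T$ is periodic, then $|\cN(E)-\cN(0)|\le C|E|^{1+\alpha}$ for all $E\in\RR$.
\end{theorem}

\begin{theorem}\label{thm:green}
Assume \textup{(T)} and \textup{(W)}. There are $\alpha>0$ and $C<\infty$, depending only on $R$, $\tau$ and $\phi$, such that for every $\Lambda\subseteq\ZZ^2$, all $x,y\in\Lambda$ and every $\varepsilon\in\,]0,1]$,
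\begin{equation}
 \EE\big\|\one_x(\HH_\Lambda-\ii\varepsilon)^{-1}\one_y\big\|\le C(1+|x-y|)^{-\alpha}.
\end{equation}
For finite $\Lambda$ the bound also holds at $\varepsilon=0$.
\end{theorem}

\begin{remarks}
\leavevmode
\begin{enumerate}
\item Up to normalisation, the left-hand side of \eqref{dos1} is the mean local density of states at the Fermi energy with Lorentzian broadening $\varepsilon$. We make no pointwise claim about the density of states at energies $E\neq0$.
\item Summing \eqref{dos2} over a finite set $\Lambda$ bounds the mean number of eigenvalues in $[-\varepsilon,\varepsilon]$ by $C\varepsilon^{1+\alpha}|\Lambda|$. This is a Wegner estimate with a superlinear power of $\varepsilon$. Equivalently, it bounds the number of small singular values of the non-self-adjoint Anderson model $T+W$.
\item The constants are uniform in $T$ and $\Lambda$. So both may be random, independently of $W$, as long as (T) holds with fixed $R$ and $\tau$. This covers vacancies and bond disorder. Films with $n$ layers are covered through the embedding $(x_1,x_2,j)\mapsto(nx_1+j,x_2)$.
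\item Randomness in $V$ alone is not enough in general. For $B=0$ we have $\HH=H\oplus(-H)$, whose density of states is typically positive at zero \cite{We,HM}. The case of a $d$-wave $B_0$ with $b=0$ remains open.
\end{enumerate}
\end{remarks}

The vanishing is not due to a gap or a Lifshits tail, as the next result shows.

\begin{proposition}\label{prop:lower}
Assume in addition that $\phi$ is continuous and strictly positive. Then the left-hand side of \eqref{dos1} is at least $c\,\varepsilon\ln(1/\varepsilon)$. If $T$ is periodic, then $\limsup_{E\downarrow0}E^{-2}\big(\cN(E)-\cN(0)\big)>0$.
\end{proposition}

The theorems rest on the following estimate. It says that absorption far away from a site has little influence there. Its proof occupies Sections~\ref{sec:modes} and~\ref{sec:MW}.

\begin{proposition}[Mermin--Wagner estimate]\label{prop:MW}
There are $\nu\in\,]0,\frac12]$ and $C<\infty$ with the following property. Let $\Lambda\subset\ZZ^2$ be finite, $o\in\Lambda$ and $L\ge1$, and put $\Gamma:=\{x\in\Lambda:|x-o|\le L\}$. Let $\eta=0$ on $\Gamma$ and $0<\eta\le2$ on $\Lambda\sm\Gamma$. Then
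\begin{equation}
 \PP\big[K_{oo}(\eta)\ge L^{-2\nu}\big]\le CL^{-\nu}.
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorems~\ref{thm:dos} and~\ref{thm:green}]
Restrictions to an increasing sequence of finite sets converge in the strong resolvent sense. So it suffices to prove \eqref{dos1} and Theorem~\ref{thm:green} for finite $\Lambda$.

Let $o$, $L$ and $\Gamma$ be as in Proposition~\ref{prop:MW}. We claim that
\begin{equation}\label{small-eta}
 \EE\,K_{oo}(\eta)^{3/2}\le CL^{-\nu/7}\quad\text{if } 0<\eta\le2 \text{ on }\Lambda\text{ and }\eta\le L^{-6}\text{ on }\Gamma .
\end{equation}
Let primes refer to $\eta':=\eta\one_{\Lambda\sm\Gamma}$. Put $\Phi:=(\delta_o,0)$ and $\Xi:=\|\one_\Gamma\GG'\Phi\|$. From $\GG'-\GG=\GG\,\eta\one_\Gamma\,\GG'$ and \eqref{ward} we get
\[
 |K_{oo}-K'_{oo}|\le K_{oo}^{1/2}L^{-3}\,\Xi\le\tfrac12K_{oo}+\tfrac12L^{-6}\Xi^2 .
\]
Hence $K_{oo}\le2K'_{oo}+L^{-6}\Xi^2$. Lemma~\ref{lem:apriori} gives $\EE\,\Xi\le CL^2$. Therefore Proposition~\ref{prop:MW} and Markov's inequality imply
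\[ \PP[K_{oo}\ge3L^{-2\nu}]\le CL^{-\nu}+CL^{\nu-1}\le CL^{-\nu}. \]
Since $\EE K_{oo}^{7/4}\le C$, H\"older's inequality proves \eqref{small-eta}.

Now take $\eta\equiv\varepsilon$. By Lemmas~\ref{lem:chiral} and~\ref{lem:site}, the trace in \eqref{dos1} equals $2K_{xx}$. So \eqref{small-eta} with $o=x$ and $L=\varepsilon^{-1/6}$ proves \eqref{dos1}. The inequality $\one_{[-\varepsilon,\varepsilon]}(E)\le2\varepsilon^2/(E^2+\varepsilon^2)$ then gives \eqref{dos2}, for finite and infinite $\Lambda$.

The norm in Theorem~\ref{thm:green} equals $\|\GG(x,y)\|$ with $\eta\equiv\varepsilon$. By Lemma~\ref{lem:apriori} we may assume $|x-y|\ge2$. If $\varepsilon\le|x-y|^{-1/2}$, we apply \eqref{small-eta} to the absorption $\varepsilon+\one_y$, with $o=x$ and $L=|x-y|^{1/12}$, and insert the result into \eqref{offdiag}. If $\varepsilon>|x-y|^{-1/2}$, we use the Combes--Thomas bound $\|\GG(x,y)\|\le2\varepsilon^{-1}\e^{-c\varepsilon|x-y|}$. It holds because conjugation with $\e^{c\varepsilon|\cdot-y|}$ changes $\HH_\Lambda$ by at most $\varepsilon/2$ in norm when $c$ is small. The case $\varepsilon=0$ follows from Fatou's lemma.
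\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Again let $\Lambda$ be finite and $\eta\equiv\varepsilon$. Apply Lemma~\ref{lem:apriori} on $\Lambda\sm\{x\}$ to the term subtracted in the Schur complement \eqref{site}. This gives $\EE(\sigma+|w|)\le C$. So there is a constant $M\ge1$ such that $\varepsilon\le\sigma\le M$ and $|w|\le M$ with probability at least $1/2$. On this event, the average of $K_{xx}$ over $W_x$ is at least
\[
 c\int_{|v|\le3M}\frac{\sigma\,\dd v}{\sigma^2+|v|^2}=c\pi\sigma\ln\Big(1+\frac{9M^2}{\sigma^2}\Big)\ge c\,\varepsilon\ln\frac1\varepsilon ,
\]
because the middle expression increases with $\sigma\in\,]0,M]$. This proves the first claim.

By \eqref{dos2}, $\cN$ is continuous at $0$, and $\dd\cN$ is even. If $\cN(E)-\cN(0)=o(E^2)$, an integration by parts would give $\int\varepsilon(E^2+\varepsilon^2)^{-1}\dd\cN(E)=o(\varepsilon\ln(1/\varepsilon))$. This contradicts the first claim.
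\end{proof}

\section{Gaussian zero modes}\label{sec:modes}

Let $\Lambda$, $o$, $L$, $\Gamma$ and $\eta$ be as in Proposition~\ref{prop:MW}, and put $O:=\Lambda\sm\Gamma$. All matrices decompose over the connected components of $\Lambda$, so we may assume that $\Lambda$ is connected. If $O=\emptyset$, then $K=0$. Hence we also assume $O\ne\emptyset$.

Given $W$, let $\psi\in\CC^\Lambda$ be a centred, circularly symmetric complex Gaussian vector with covariance $K(\eta)$. From now on $\PP$ and $\EE$ include this extra randomness. Lemma~\ref{lem:apriori} gives
\begin{equation}\label{psi2}
 \EE|\psi_o|^2=\EE K_{oo}\le C .
\end{equation}
We will see that $\psi$ solves $a\psi=0$ on $\Gamma$. First we show that it is unlikely to be much smaller at a site than at a neighbouring one.

\begin{lemma}\label{lem:ratio}
For $k$ separated pairs and all $r_i,r_i'>0$,
\begin{equation}\label{ratio}
 \PP\big[|\psi_{x_i}|<r_i\text{ and }|\psi_{y_i}|>r_i'\text{ for all }i\big]\le C^k\prod_{i=1}^k\Big(\frac{r_i}{r_i'}\Big)^{s}.
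\end{equation}
In particular, almost surely $\psi_x\ne0$ for all $x\in\Lambda$.
\end{lemma}

\begin{proof}
The event is open in $\psi$, and almost surely $K(\eta+\varepsilon\one_\Gamma)\to K(\eta)$ as $\varepsilon\downarrow0$. By the portmanteau theorem and Fatou's lemma, it suffices to prove \eqref{ratio} for an arbitrary absorption with $0<\eta\le2$ on all of $\Lambda$. Then $(W,\psi)$ has the joint density
\begin{equation}\label{joint}
 \frac{Z}{\pi^{|\Lambda|}\eta^\Lambda}\,
 \exp\Big(-\sum_{x\in\Lambda}\big[\eta_x|\psi_x|^2+\eta_x^{-1}|(a\psi)_x|^2\big]\Big)\prod_{x\in\Lambda}\phi(W_x).
\end{equation}
We may assume $q:=\prod_i r_i/r_i'\le1$. Put $Z':=Z(\Lambda\sm Y,\Lambda\sm X)$. By Lemma~\ref{lem:delete} we have $\PP[Z>Z'/q]\le C^kq^s$.

On the complementary event we replace $Z$ by $Z'/q$ in \eqref{joint}, noting that $Z'$ does not depend on the $W_{y_i}$. We integrate in three steps. First, for $y=y_i$ and $|\psi_y|>r_i'$,
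\[
 \int_\CC\phi(W_y)\,\e^{-|(T\psi)_y+W_y\psi_y|^2/\eta_y}\,\dd W_y\le\frac{\pi\|\phi\|_\infty\eta_y}{(r_i')^2}.
\]
Second, fix $\psi$ on $X$. What remains of the sum in the exponent is a non-negative quadratic polynomial in $(\psi_x)_{x\notin X}$. By \eqref{Zschur}, its quadratic part has determinant $Z'/\eta^{\Lambda\sm Y}$. So the integral over these variables is at most $\pi^{|\Lambda|-k}\eta^{\Lambda\sm Y}/Z'$. Third, the variables $\psi_{x_i}$ contribute $\prod_i\pi r_i^2$.

The factors $Z'$ and all powers of $\eta$ cancel, and the remaining densities $\phi$ integrate to one. The result is at most $(\pi\|\phi\|_\infty)^kq$. This proves \eqref{ratio}.

Return to the original $\eta$. Taking $k=1$ and $r_1\downarrow0$ shows that $\PP[\psi_x=0,\ \psi_y\neq0]=0$ whenever $x\sim y$. For $y\in O$ we have $K_{yy}\ge\eta_y\|\one_y\GG(\delta_y,0)\|^2$ by \eqref{ward}. If $K_{yy}$ were zero, then $\Psi:=\GG(\delta_y,0)$ would vanish on $O$ by \eqref{ward}. The equation $\Aa\Psi=0$ on $\Gamma$ would then force $\Psi=0$, because $a_{\Gamma\Gamma}$ is invertible, which is absurd. Hence $\psi_y\ne0$ almost surely, and the last claim follows since $\Lambda$ is connected.
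\end{proof}

We may therefore define $t_x:=\ln|\psi_x|$. For an edge $e=\{x,y\}$ we write $|\nabla_et|:=|t_x-t_y|$.

\begin{lemma}\label{lem:osc}
Let $L\ge2$ and $A>0$. Let $F$ be a non-empty connected set of edges, one of which contains $o$. Then
\[
 \PP\Big[\sum_{e\in F}|\nabla_et|>A,\ |t_o|\le\ln L\Big]\le C^{|F|}\e^{-cA}\ln L .
\]
\end{lemma}

\begin{proof}
Fix integers $m_x$ on the vertices of $F$, and consider the event that $\lfloor t_x\rfloor=m_x$ for all of them. Orient each edge $e=(x,y)$ of $F$ so that $j_e:=m_y-m_x\ge0$. Sort the oriented edges into at most $\kappa^2$ classes, according to $y-x$ and the residue of $x$ modulo $(2R+1)\ZZ^2$. The pairs in one class are separated, and some class carries at least the fraction $\kappa^{-2}$ of $\sum_ej_e$. We apply Lemma~\ref{lem:ratio} to this class with $r_i=\e^{m_{x_i}+1}$ and $r_i'=\e^{m_{y_i}-1}$. It bounds the probability of the event by
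\[ C^{|F|}\exp\Big(-s\kappa^{-2}\sum_{e\in F}j_e\Big). \]

On the event of the lemma we have $\sum_ej_e>A-|F|$, and $m_o$ takes at most $C\ln L$ values. Since $F$ is connected, the family $(m_x)$ is determined by $m_o$, the numbers $j_e$ and the orientations. Use half of the exponential decay to extract the factor $\e^{-c(A-|F|)}$, and the other half to sum over the $j_e$.
\end{proof}

Finally, we change variables from the potential to the zero mode.

\begin{lemma}\label{lem:density}
Almost surely
\begin{equation}\label{Wpsi}
 W_x=-\frac{(T\psi)_x}{\psi_x}\qquad\text{for all }x\in\Gamma .
\end{equation}
With $W$ on $\Gamma$ given by \eqref{Wpsi}, the pair $\big((W_x)_{x\in O},\psi\big)$ has the density
\begin{equation}\label{density}
 Z\;\Theta\;\prod_{x\in\Lambda}\phi(W_x),\qquad
 \Theta:=\prod_{x\in O}\frac{\exp\big(-\eta_x|\psi_x|^2-\eta_x^{-1}|(a\psi)_x|^2\big)}{\pi\eta_x},
\end{equation}
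with respect to the measure $\dd\mu:=\prod_{x\in O}\dd W_x\,\dd\psi_x\prod_{x\in\Gamma}|\psi_x|^{-2}\dd\psi_x$.
\end{lemma}

\begin{proof}
Suppose $a_{\Gamma\Gamma}$ is invertible. Let $J:\CC^O\to\CC^\Lambda$ extend a vector by the solution of $(a\psi)|_\Gamma=0$. Then $aJ$ vanishes on $\Gamma$ and equals $\tilde a:=a_{OO}-a_{O\Gamma}a_{\Gamma\Gamma}^{-1}a_{\Gamma O}$ on $O$. Put $M:=\eta_O+\tilde a^*\eta_O^{-1}\tilde a$.

Consider the equation $\Aa(f,g)=(h,0)$. Its second row gives $f=Jf_O$ and $g_O=-\eta_O^{-1}\tilde af_O$. Applying $J^*$ to its first row then gives $Mf_O=J^*h$. Hence $K=JM^{-1}J^*$. This means that $\psi=J\psi_O$, where $\psi_O$ is Gaussian with covariance $M^{-1}$. In particular \eqref{Wpsi} holds.

Taking the Schur complement of $\Aa$ onto $O$ gives $Z=|\det a_{\Gamma\Gamma}|^2\eta^O\det M$. So $(W,\psi_O)$ has the Lebesgue density
\[ Z\,|\det a_{\Gamma\Gamma}|^{-2}\,\Theta\,\prod_{x\in\Lambda}\phi(W_x). \]

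On the open set where $a_{\Gamma\Gamma}$ is invertible and no $\psi_x$ vanishes, the map $(W,\psi_O)\mapsto(W_O,\psi)$ is holomorphic and injective, with inverse given by \eqref{Wpsi}. This set has full probability. Its image omits only the zeros of the $\psi_x$ and of a non-zero rational function, which form a null set. At fixed $W_O$ and $\psi_O$, differentiating $(a\psi)|_\Gamma=0$ gives $a_{\Gamma\Gamma}\,\dd\psi_\Gamma+\operatorname{diag}(\psi_\Gamma)\,\dd W_\Gamma=0$. The real Jacobian of $\psi_\Gamma\mapsto W_\Gamma$ is thus $|\det a_{\Gamma\Gamma}|^2\prod_{x\in\Gamma}|\psi_x|^{-2}$, and \eqref{density} follows.
\end{proof}

\section{The Mermin--Wagner estimate}\label{sec:MW}

We keep the setting of Section~\ref{sec:modes}. The factors $\phi(W_x)$ in \eqref{density} are not smooth functions of $\psi$. The density $\phi$ may have jumps, and \eqref{Wpsi} is singular where $\psi_x$ is small. We therefore split off a smooth part at each site and leave the remainder undeformed.

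\begin{proof}[Proof of Proposition~\ref{prop:MW}]
We may assume that $L$ is large. Put $\ell:=L^{1/2}$ and $\omega_x:=\max\{|x-o|,\ell\}^{-2}$. Since the dimension is two,
\begin{equation}\label{weights}
 \sum_{x\in\Gamma}\omega_x\le C\ln L,\qquad\sum_{x\in\Gamma}\omega_x^2\le C/L .
\end{equation}

\smallskip\noindent
Step 1: \emph{Soft and rigid sites.} We will fix a small $\delta>0$ and a large $M$ in Step~2, depending only on $R$, $\tau$ and $\phi$.

Replace $\phi$ by its lower semicontinuous envelope, which changes it only on a null set. There is $u\in C_c^\infty(\CC)$ with $u\ge0$, $u^8\le\phi$ and $\int u^8\ge1-\delta$. To obtain it, approximate $\phi^{1/8}$ from below by a continuous function $h\ge0$ of compact support, and mollify $(h-\varepsilon)_+$ for a small $\varepsilon>0$.

Choose also $\zeta\in C_c^\infty(\RR)$ with $\one_{[-M,M]}\le\zeta\le\one_{[-M-1,M+1]}$, and set
\begin{equation}
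 u_x:=u(W_x)\prod_{y\sim x}\zeta(t_y-t_x),\qquad x\in\Lambda .
\end{equation}
Let $\xi_x$ be independent uniform variables on $[0,1]$, independent of $(W,\psi)$. Call $x$ \emph{soft} if $\xi_x\phi(W_x)<u_x^8$, and \emph{rigid} otherwise. Let $\cS$ be the set of soft sites. By Lemma~\ref{lem:density}, the triple $(W_O,\psi,\cS)$ has the density
\begin{equation}\label{f}
 f=Z\;\Theta\;\prod_{x\in\cS}u_x^8\prod_{x\notin\cS}\big(\phi(W_x)-u_x^8\big)
\end{equation}
with respect to the product $\tilde\mu$ of $\mu$ and the counting measure.

\smallskip\noindent
Step 2: \emph{The good event.} For a constant $C_0$ chosen below, let $\mathcal G$ be the event that the following conditions hold.
\begin{itemize}
\item[(a)] Every self-avoiding path from $o$ with $n\ge\ell/R$ edges contains at most $n/4$ rigid sites.
\item[(b)] $\omega_xu_x^{-2}\le L^{-1/4}$ for all $x\in\cS\cap\Gamma$.
\item[(c)] $\sum_{x\in\cS\cap\Gamma}\omega_xu_x^{-2}\le C_0\ln L$.
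\end{itemize}
We claim that
\begin{equation}\label{good}
 \PP\big[\mathcal G^c,\ |t_o|\le\ln L\big]\le CL^{-1/2}.
\end{equation}

A rigid site $x$ is of at least one of two types. Either $\xi_x\phi(W_x)\ge u(W_x)^8$, or $|t_y-t_x|>M$ for some $y\sim x$. Events of the first type are independent and have probability at most $\delta$.

Fix a path as in (a), and let $F$ be the set of edges meeting it, so that $|F|\le2\kappa n$. If the path has more than $n/4$ rigid sites, then more than $n/8$ of them are of the same type. For the second type this implies $\sum_{e\in F}|\nabla_et|>Mn/16$. By Lemma~\ref{lem:osc}, the probability that the path violates (a) while $|t_o|\le\ln L$ is at most
\[ 2^{n+1}\delta^{n/8}+C^{n}\e^{-cMn/16}\ln L . \]
Here $C$ and $c$ do not depend on $\delta$ or $M$. We fix $\delta$ and $M$ so that this bound is at most $(\e\kappa)^{-n}\ln L$. There are at most $\kappa^n$ paths with $n$ edges. So (a) contributes at most $C\e^{-\ell/R}\ln L$ to \eqref{good}.

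At a soft site we have
\[ u_x^{-2}\le c_x:=\big(\xi_x\phi(W_x)\big)^{-1/4}\,\one_{\{u(W_x)>0\}} . \]
The $c_x$ are independent and identically distributed, with $\EE c_x^2=2\int_{\{u>0\}}\phi^{1/2}<\infty$. By \eqref{weights} and Markov's inequality, (b) fails with probability at most $CL^{-1/2}$. By \eqref{weights} and Chebyshev's inequality, (c) fails with probability at most $C/L$ if $C_0$ is large enough. This proves \eqref{good}.

\smallskip\noindent
Step 3: \emph{The profile.} Suppose that $\cS$ satisfies (a). Give an edge length $1$ if both its endpoints are soft, and length $0$ otherwise. Let $D(x)$ be the resulting distance from $o$ to $x$. It is constant on $[x]$ for every rigid $x$, and it changes by at most $1$ along any edge. A path from $o$ to $x$ has at least $|x-o|/R$ edges. So (a) implies $D(x)\ge|x-o|/(2R)$ whenever $|x-o|\ge\ell$.

Define
\begin{equation}
 \theta_x:=\max\Big\{0,\ \ln\frac{L}{4R\max\{D(x),\ell\}}\Big\}.
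\end{equation}
This function depends only on $\cS$. It vanishes for $|x-o|\ge L/2$, and for large $L$ it has the following properties:
\begin{itemize}
\item $\theta=0$ on $[x]$ for every $x\in O$;
\item $\theta$ is constant on $[x]$ for every rigid $x$;
\item $|\theta_y-\theta_x|\le2/\max\{D(x),\ell\}\le4R\,\omega_x^{1/2}\le1$ for $y\sim x$;
\item $\theta_o=\ln\big(L^{1/2}/(4R)\big)\ge\frac13\ln L$, a value independent of $\cS$.
\end{itemize}
For $z\in\CC$ consider the bijection
\[ \mathcal T_z:(W_O,\psi,\cS)\mapsto(W_O,\e^{z\theta}\psi,\cS) \]
of the set of configurations satisfying (a). It preserves $\tilde\mu$, because $\theta=0$ on $O$ and $|\psi_x|^{-2}\dd\psi_x$ is invariant under complex multiplication.

\smallskip\noindent
Step 4: \emph{The submean inequality.} We claim that there is a constant $C_1\ge1$ such that for $0<\gamma\le1$ and every configuration in $\mathcal G$ with $f>0$,
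\begin{equation}\label{submean}
 \ln f\le C_1\gamma^2\ln L+\frac1{2\pi}\int_0^{2\pi}\ln\big(f\circ\mathcal T_{\gamma\e^{\ii\vartheta}}\big)\,\dd\vartheta .
\end{equation}
We go through the factors of \eqref{f}. By \eqref{Wpsi}, the potential at $x\in\Gamma$ in the deformed configuration is
\begin{equation}\label{Wz}
 W_x(z)=W_x-\sum_{y\sim x}T_{xy}\,\frac{\psi_y}{\psi_x}\,\big(\e^{z(\theta_y-\theta_x)}-1\big).
\end{equation}
This is an entire function of $z$, and the potential on $O$ does not move. By Lemma~\ref{lem:Z}(i), $\ln Z$ is at most its own mean over the circle $|z|=\gamma$.

The factor $\Theta$ does not change under $\mathcal T_z$. Neither do the factors of rigid sites and of sites in $O$, because $\theta$ is constant on their neighbourhoods.

It remains to consider $x\in\cS\cap\Gamma$. Here $u_x>0$, so $|\psi_y/\psi_x|\le\e^{M+1}$ for all $y\sim x$. Consider
\[ u_x(z)=u\big(W_x(z)\big)\prod_{y\sim x}\zeta\big(t_y-t_x+(\theta_y-\theta_x)\Re z\big) \]
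as a function of $(\Re z,\operatorname{Im}z)$ on the disc $|z|\le1$. By \eqref{Wz}, its first derivatives are bounded by $C\omega_x^{1/2}$ and its second derivatives by $C\omega_x$. Condition (b) then gives $u_x(z)\ge u_x/2$ on the disc, if $L$ is large. Since $u$ is bounded, the Laplacian of $\ln u_x(z)$ is at least $-C\omega_xu_x^{-2}$. Therefore
\[
 \ln u_x\le C\gamma^2\omega_xu_x^{-2}+\frac1{2\pi}\int_0^{2\pi}\ln u_x(\gamma\e^{\ii\vartheta})\,\dd\vartheta .
\]
Summing over $x$ and using (c) proves \eqref{submean}.

\smallskip\noindent
Step 5: \emph{Conclusion.} Let $L^{-1}\le r\le1$ and $\cE:=\mathcal G\cap\{|\psi_o|\ge r\}$. Since $\mathcal T_z$ preserves $\tilde\mu$, we have for $z=\gamma\e^{\ii\vartheta}$
\[
 \int_\cE f\circ\mathcal T_z\,\dd\tilde\mu=\PP[\mathcal T_z\cE]\le\PP\big[|\psi_o|\ge r\,\e^{\gamma\theta_o\cos\vartheta}\big]\le p(\vartheta).
\]
By \eqref{psi2} we may take $p(\vartheta):=Cr^{-2}\e^{-2\gamma\theta_o\cos\vartheta}$ if $\cos\vartheta>0$, and $p(\vartheta):=1$ otherwise.

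Write $\langle\cdot\rangle$ for the mean over $\vartheta$. On $\cE$, \eqref{submean} and Jensen's inequality give
\[
 f\le L^{C_1\gamma^2}\,\e^{\langle\ln p\rangle}\,\big\langle (f\circ\mathcal T_z)/p\big\rangle .
\]
The integral of the last factor over $\cE$ is at most $1$. Hence
\[
 \PP[\cE]\le L^{C_1\gamma^2}\e^{\langle\ln p\rangle}=Cr^{-1}L^{C_1\gamma^2}\e^{-2\gamma\theta_o/\pi}\le Cr^{-1}L^{C_1\gamma^2-\gamma/5}.
\]
We choose $\gamma:=1/(10C_1)$, $\nu:=\gamma/20$ and $r:=L^{-\nu}$. Then $\PP[\cE]\le CL^{-\nu}$.

If $|\psi_o|\ge r$, then either $\cE$ occurs, or $|\psi_o|>L$, or the event in \eqref{good} occurs. Together with \eqref{psi2} this yields $\PP[|\psi_o|\ge L^{-\nu}]\le CL^{-\nu}$. Given $W$, the variable $|\psi_o|^2$ is exponentially distributed with mean $K_{oo}$. So it is at least $K_{oo}$ with probability $1/\e$, and
\[ \PP[K_{oo}\ge L^{-2\nu}]\le\e\,\PP[|\psi_o|\ge L^{-\nu}]\le CL^{-\nu}. \qedhere\]
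\end{proof}

\end{document}
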